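\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.9cm,right=2.9cm,top=2.8cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\M{\mathcal M}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Minimax eigenvalues depend on the index]
{The minimax eigenvalues of the $1$-Laplacian and of the $p$-Laplacian depend on the index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we compare the three sequences of minimax eigenvalues of the Dirichlet $p$-Laplacian, $1\le p<\infty$, that are defined through the Krasnoselskii genus, the cohomological index and the odd images of spheres. We prove that for every $p\ne2$, the $1$-Laplacian included, no two of them coincide in general. The examples are smooth bounded domains of any dimension $N\ge\max\{3,p\}$, and also planar ones when $1<p<2$. They come from a universality theorem: up to suspension, every finite complex with a free involution is a homotopy retract of a sublevel set of the Rayleigh quotient. We also show that the first three terms of the sequences always agree, that for $p=1$ the fourth ones need not, and that each sequence obeys a Weyl law.
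\end{abstract}

\maketitle

\section{Introduction}

Multiplicity theorems for even functionals rest on some way of measuring a symmetric set. Bartsch's Fountain Theorem \cite{Bartsch0} works with odd images of balls, whereas the theorems of Clark and Heinz \cite{Heinz} use the Krasnoselskii genus. In 1986, Szulkin \cite{Szulkin} carried minimax methods over to sums of a $C^1$ functional and a convex lower semicontinuous one. In 2023, Alves, Molica Bisci and da Silva \cite{AMS} obtained theorems of both kinds for that class and studied a problem driven by the $1$-Laplacian. Each scheme gives its own sequence of critical values, and the theory does not tell whether these sequences are the same.

The standard test case is the eigenvalue problem
$$
\left\{\begin{aligned}
-&\Delta_p u=\lambda|u|^{p-2}u\;\;\mbox{in}\;\;\Omega,\\
&u=0\;\;\mbox{on}\;\;\partial\Omega,
\end{aligned}\right.\leqno{(P)}
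$$
where $\Omega\subset\R^N$ is a bounded domain. In 1987, Garc\'ia Azorero and Peral \cite{GP} used the genus to construct a sequence $(\lambda_k^g)$ of eigenvalues of $(P)$. In 1999, Dr\'abek and Robinson \cite{DR} needed linking sets for resonant problems, and defined a sequence $(\lambda_k^s)$ by means of odd images of spheres. In 2003, Perera \cite{Perera} needed nontrivial critical groups, and introduced a sequence $(\lambda_k^c)$, now usually defined by the cohomological index of Fadell and Rabinowitz \cite{FR}; see \cite{PAO}. For $p=1$ the energy is only convex and lower semicontinuous in $L^1(\Omega)$, and the minimax values were studied in \cite{Chang,DM,LS}. One always has
\begin{equation}\label{order}
\lambda_k^g\le\lambda_k^c\le\lambda_k^s .
\end{equation}
Equality is known when $p=2$, when $N=1$, and when $k\le2$; see \cite{AT,Bobkov,CFG,DR}. The following question has been left open since these sequences were introduced.
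\\ \\
\textbf{Question 1}: Do the sequences $(\lambda_k^g)$, $(\lambda_k^c)$ and $(\lambda_k^s)$ coincide?
\\

The closest results we know concern eigenvalues lying outside a minimax sequence. Binding and Rynne \cite{BR} found such eigenvalues for periodic and Neumann problems with weights. In 2026, Bobkov \cite{Bobkov} found one for $(P)$ itself, in a rectangle and for $p>2$ close to $2$. To the best of our knowledge, no example separating two of the minimax sequences was available.

In the present paper we answer Question 1 in the negative, under the condition
\begin{itemize}
\item[$(H)$] \textit{$N\ge2$, $1\le p\le N$, $p\ne2$ and $(N,p)\ne(2,1)$.}
\end{itemize}
Let $j\in\N$. By removing finitely many small balls from any given smooth bounded domain, we obtain a domain in which $\lambda^g_{k+j}<\lambda^c_k$ for some $k$, and another one in which $\lambda^c_{k+j}<\lambda^s_k$ for some $k$; see Theorem \ref{main1}. The difference is not merely one of multiplicities. A genus eigenvalue may be absent from the cohomological sequence, and a cohomological eigenvalue may be absent from the spherical one; see Theorem \ref{main2}.

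For $p=2$ the nonempty sublevel sets of the Rayleigh quotient are homotopy spheres, which explains why the index is irrelevant in that case. This leads to a second question.
\\ \\
\textbf{Question 2}: Which spaces can occur in the sublevel sets when $p\ne2$?
\\

Our main abstract result, Theorem \ref{universal}, says that all of them do, up to suspension. Every finite complex with a free involution, joined with a suitable sphere, is an equivariant homotopy retract of a sublevel set in some smooth domain. For the $1$-Laplacian one suspension is enough.

Finally, we determine some properties that the three sequences do share. Equality holds in \eqref{order} for $k\le3$, in every domain and for every $p\ge1$; see Theorem \ref{three}. This is sharp for the $1$-Laplacian, since any prescribed number of genus eigenvalues may lie below $\lambda_4^c$. At the other end of the spectrum, Friedlander \cite{Friedlander} conjectured in 1989 a Weyl law for the minimax eigenvalues, and Mazurowski \cite{Mazurowski} proved it in 2019 for $(\lambda_k^c)$ and $p>1$. By Theorem \ref{main1} the other two sequences need an argument of their own. We give it in Theorem \ref{Weyl}, for all $p\ge1$.

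The proof of the universality theorem has three stages. We first realize the given space by a $p$-Laplacian on a finite graph, then imitate the graph by a potential, and lastly imitate the potential by holes. Passing through graphs follows Colin de Verdi\`ere's work on the linear case \cite{CdV}. The graph used for $p=1$ is modelled on the box complexes of combinatorial topology, whose universality is due to Csorba \cite{Csorba}. The second stage relies on Picone's identity \cite{AH}. The third is the homogenization of Cioranescu and Murat \cite{CM}, proved here with the annulus argument of Ansini and Braides \cite{AB}. The space that separates the indices is the projective space studied by Pfister and Stolz \cite{PS}.

We do not decide Question 1 when $p>N$ or $(N,p)=(2,1)$, and we do not know whether the three Weyl constants are equal.

The paper is organized as follows: Section 2 collects what we need about the three indices. In Section 3 we prove the universality theorem, and Section 4 contains the applications to minimax eigenvalues.
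\\ \\
\textbf{Notation} Throughout the paper:
\begin{enumerate}
\item[$\bullet$] $1\le p<\infty$, and $q:=p/(p-1)$ if $p>1$;
\item[$\bullet$] $\|\cdot\|_p$ is the norm of $L^p$, $|\cdot|_p$ is the $\ell^p$ norm of a vector, and $|\cdot|$ is the Euclidean norm;
\item[$\bullet$] $E(u):=\int|\nabla u|^p$, $Q_V(u):=E(u)+\int V|u|^p$, and functions of $W_0^{1,p}$ are extended by zero;
\item[$\bullet$] $a^\pm:=\max\{\pm a,0\}$;
\item[$\bullet$] odd maps are always continuous, and homotopies between them consist of odd maps unless we say otherwise;
\item[$\bullet$] a \textit{perforation} of a domain $D$ is the set obtained by removing finitely many disjoint closed balls contained in $D$.
\end{enumerate}

\section{Index theories, minimax values and preliminary results}

\subsection{Three indices}
Let $A$ be a compact metric space with a continuous involution $x\mapsto-x$ without fixed points. The genus $\gamma_g(A)$ is the least $k$ for which there is an odd map $A\to S^{k-1}$. The spherical index $\gamma_s(A)$ is the largest $k$ for which there is an odd map $S^{k-1}\to A$. The cohomological index $\gamma_c(A)$ is the largest $k$ such that $w^{k-1}\ne0$, where $w\in H^1(A/\pm;\Z_2)$ is the class of the double covering in Alexander--Spanier cohomology. All three vanish on the empty set. The symbol $*$ stands for any of the letters $g,c,s$. The next facts are standard; see \cite{FR,PAO,Rabinowitz}.

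\begin{proposition}\label{index}
The following properties hold:
\begin{itemize}
\item[$i)$] $\gamma_*(S^{k-1})=k$, and $\gamma_*(A)\le\gamma_*(B)$ if there is an odd map $A\to B$. In particular $\gamma_s\le\gamma_c\le\gamma_g$.
\item[$ii)$] For $*\in\{g,c\}$ and compact symmetric sets, $\gamma_*(A_1\cup A_2)\le\gamma_*(A_1)+\gamma_*(A_2)$.
\item[$iii)$] For $*\in\{g,c\}$, a compact symmetric subset of a sphere has a compact symmetric neighbourhood with the same index.
\end{itemize}
\end{proposition}

\subsection{Minimax values}
For a bounded open set $\Omega$, put
$$\M(\Omega):=\{u\in W_0^{1,p}(\Omega):\|u\|_p=1\},\qquad \M^a(\Omega):=\{u\in\M(\Omega):E(u)\le a\}.$$
Given $V\in L^\infty(\Omega)$, we define
$$\lambda_k^*(\Omega,V):=\inf\Big\{\max_AQ_V:\ A\subset\M(\Omega)\ \text{compact and symmetric},\ \gamma_*(A)\ge k\Big\}$$
and $\lambda_k^*(\Omega):=\lambda_k^*(\Omega,0)$. These numbers are nondecreasing in $V$ and $1$-Lipschitz with respect to $\|V\|_\infty$.

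\begin{lemma}\label{smooth}
Let $D$ be a smooth bounded domain and $\delta>0$. There is a bounded linear operator $T_\delta:L^p(D)\to C^1(\overline D)$, whose values have compact support in $D$, such that
$$E(T_\delta u)\le(1+\delta)E(u),\qquad\|T_\delta u-u\|_p\le\delta E(u)^{1/p}\qquad\forall u\in W_0^{1,p}(D).$$
If $p=1$, this also holds for $u\in BV(D)$, with $\Psi(u):=\int_D|Du|+\int_{\partial D}|u|$ in place of $E(u)$.
\end{lemma}
\begin{proof}
Extend $u$ by zero and transport it, for a short time, by the flow of a smooth vector field that points into $D$ along $\partial D$. Then convolve with a mollifier of small radius. The flow is $C^1$-close to the identity, and convolution does not increase $E$. When $p=1$, recall that $\Psi(u)$ is the total variation of the extended function.
\end{proof}

\begin{remark}\rm
By Lemma \ref{smooth}, in a smooth domain the numbers $\lambda_k^*$ do not change if compactness is understood in $L^p$; compare \cite{DM}. For $p=1$ they are therefore the minimax values of the lower semicontinuous functional $\Psi$ on the unit sphere of $L^1$.
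\end{remark}

\subsection{Polyhedra with an involution}\label{poly}
A \textit{$\Z_2$-polyhedron} is a double covering $X$ of a nonempty finite simplicial complex, with the deck transformation as involution. After a barycentric subdivision, a set of vertices of $X$ spans a simplex if and only if its elements are pairwise adjacent, and no vertex is adjacent to its antipode. Send the pairs of antipodal vertices to $\pm e_1,\dots,\pm e_d\in\R^d$, extend linearly and normalize. This identifies $X$ with a symmetric subset of $S^{d-1}$, whose cone is
\begin{equation}\label{cone}
\hat X=\{x\in\R^d:\ \epsilon x_ix_j\le0\ \ \forall(i,j,\epsilon)\in\mathcal N\}.
\end{equation}
Here $\mathcal N$ is the set of triples with $i<j$ and $\epsilon=\pm1$ such that $e_i$ and $\epsilon e_j$ are not adjacent.

The polyhedron $X/\pm$ is a deformation retract of a neighbourhood in $\R P^{d-1}$. By lifting, we obtain an open symmetric cone $O\subset\R^d\setminus\{0\}$ containing $X$ and an odd retraction $\rho:O\to X$, homogeneous of degree zero. The join of $X$ with a sphere, that is, its $m$-fold suspension, is
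$$X*S^{m-1}=\{(y,v)\in\hat X\times\R^m:\ |y|^2+|v|^2=1\}.$$

\begin{lemma}\label{examples}
Given $j\in\N$, there are $\Z_2$-polyhedra $X,X'$ and $d\in\N$ such that, for every $m\ge1$,
\begin{itemize}
\item[$i)$] $\gamma_c(X*S^{m-1})\le m+2$ and $\gamma_g(X*S^{m-1})\ge m+3+j$;
\item[$ii)$] $\gamma_c(X'*S^{m-1})\ge m+d-2$ and $\gamma_s(X'*S^{m-1})\le m+d-3-j$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $n:=j+4$ and $X:=S^{2n-1}/\{\pm1\}$, with the involution induced by multiplication by $\sqrt{-1}$. The covering $X\to X/\pm$ is a quotient of the $\Z_4$-covering $S^{2n-1}\to X/\pm$. Thus $w$ is the reduction of a class with coefficients in $\Z_4$, so that $w^2=Sq^1w=0$ and $\gamma_c(X)\le2$. The join is the union of two compact sets that retract onto $X$ and onto $S^{m-1}$. Hence $\gamma_c(X*S^{m-1})\le m+2$.

We claim that, for $a\ge1$,
\begin{equation}\label{K}
\text{an odd map } X*S^{a-1}\to S^{b-1}\text{ exists only if } b\ge a+n-1 .
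\end{equation}
The argument is the one of \cite{PS}; see also \cite{Bartsch}. Suspending once and enlarging the target if necessary, we obtain an odd map $X*S^{2l-1}\to S^{2l'-1}$ with $2l'-2l\le b-a+1$. It lifts to a $\Z_4$-equivariant map $S(V)\to S(V')$, where $V=n\xi\oplus l\xi^2$, $V'=l'\xi^2$ and $\xi$ is the standard character of $\Z_4$.

For a unitary representation $V$ of a finite group $G$, the kernel of $R(G)\to K_G(S(V))$ is the ideal generated by $\lambda_{-1}(V)$. This is the Thom isomorphism \cite[\S3]{Segal}. Therefore $(1-\xi)^n(1-\xi^2)^l$ divides $(1-\xi^2)^{l'}$ in $\Z[\xi]/(\xi^4-1)$. Setting $\xi=\sqrt{-1}$ and taking moduli in $\Z[\sqrt{-1}]$ gives $n/2+l\le l'$. This proves \eqref{K}, and with it Part $i)$.

Now embed $X$ in $S^{d-1}$ as above; then $d\ge2n$. Let $X'$ be the union of the closed simplices not meeting $X$ in a symmetric triangulation of $S^{d-1}$, chosen so fine that $S^{d-1}\setminus X'\subset O$. It is nonempty because $\gamma_c(X)<d$. Put $Y:=X'*S^{m-1}\subset S^{d+m-1}$. The complement of $Y$ is mapped oddly into $X$ by $(y,v)\mapsto\rho(y)$. Hence Proposition \ref{index} yields $d+m\le\gamma_c(Y)+2$.

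Finally, let $f:S^{a-1}\to Y$ be odd. As $Y$ is symmetric and disjoint from $X\times\{0\}$, the formula $(y,v)\mapsto(y,0)+|v|f(v/|v|)$ defines an odd map $X*S^{a-1}\to\R^{d+m}\setminus\{0\}$. By \eqref{K}, $a\le m+d-n+1$.
\end{proof}

\section{Network forms and the universality theorem}

\subsection{Network forms}
A \textit{network form} is a function on $\R^n\times\R^m$ of the type
$$F(t,s)=\sum_{i,h}w_{hi}|t_i-s_h|^p+\sum_ia_i|t_i|^p+\sum_hb_h|s_h|^p,$$
with \textit{weights} $w_{hi}\ge0$ and arbitrary real \textit{diagonal coefficients} $a_i,b_h$. It is \textit{planar} if the bipartite graph with edges $\{(h,i):w_{hi}>0\}$ is planar.

\begin{definition}
Let $F:\R^M\to\R$ be continuous, even and positively homogeneous of positive degree. We say that $F$ represents a $\Z_2$-polyhedron $Y$ if there exist an open symmetric cone $U\subset\R^M\setminus\{0\}$ containing $\{F\le0\}\setminus\{0\}$, and odd maps
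$$\alpha:Y\to\{F<0\},\qquad\beta:U\to Y,$$
such that $\beta\circ\alpha$ is homotopic to the identity.
\end{definition}

We may always take $\beta$ homogeneous of degree zero, and $\alpha$ with values in the unit sphere. The property is preserved by linear changes of variables. By compactness, it is also preserved by perturbations of $F$ that are uniformly small on the unit sphere. In particular, if a network form represents $Y$, then so does one with integer weights and the same graph.

\begin{proposition}\label{network}
Let $X$ be a $\Z_2$-polyhedron.
\begin{itemize}
\item[$i)$] If $p>1$ and $p\ne2$, a planar network form represents $X*S^{m-1}$ for some $m\ge1$.
\item[$ii)$] There is $p_0=p_0(X)>1$ such that, if $1\le p<p_0$, a network form represents $X*S^0$.
\end{itemize}
\end{proposition}

\begin{proof}
We use the notation of Subsection \ref{poly}.

Part $i)$ - \textit{Step 1: a quartic.} For $\xi=(x,y)\in\R^{d'}:=\R^d\times\R^{\mathcal N}$, let
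$$H(\xi):=\sum_{\nu=(i,j,\epsilon)\in\mathcal N}(\epsilon x_ix_j+y_\nu^2)^2 .$$
If $H(\xi)=0$ and $\xi\ne0$, then $x\in\hat X\setminus\{0\}$ by \eqref{cone}. So, for small $\delta>0$, the quartic form $H-\delta|\xi|^4$ represents $X$, with
$$U:=\{x\in O\},\qquad\beta(\xi):=\rho(x),\qquad\alpha(x):=\Big(x,\big(\operatorname{sgn}(x_i)\sqrt{|x_ix_j|}\big)_\nu\Big).$$
Note that $\beta\circ\alpha$ is the identity.

\textit{Step 2: a sum of $q$-th powers.} Let $Z$ be a standard Gaussian vector in $\R^{d'}$ and $h_4(r):=r^4-6r^2+3$. For unit vectors $\xi,b$, the conditional expectation of $h_4(Z\cdot b)$ given $Z\cdot\xi$ is $(\xi\cdot b)^4h_4(Z\cdot\xi)$. Consequently
$$\mathbb E\big[|Z\cdot\xi|^q\,h_4(Z\cdot b)\big]=q(q-2)\,\mathbb E|Z_1|^q\,(\xi\cdot b)^4 .$$
Here we use that $q\ne2$. Since fourth powers span the quartic forms, every quartic form is a uniform limit on the unit sphere of linear combinations of functions $|A\cdot\xi|^q$. Hence some
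$$G(\xi)=\sum_lc_l|A_l\cdot\xi|^q,\qquad c_l\in\R,\ A_l\in\R^{d'},$$
represents $X$ with the same $U,\alpha,\beta$.

\textit{Step 3: a linear system.} Introduce unknowns $\xi_r,\xi_r',\zeta_l$ and the equations
$$\xi_r+\xi_r'=0,\qquad\zeta_l+\sum_rA_{lr}^+\xi_r'+\sum_rA_{lr}^-\xi_r=0 .$$
Their coefficients are nonnegative, and they say that $\xi'=-\xi$ and $\zeta_l=A_l\cdot\xi$.

The graph joining each equation to its unknowns can be made planar by the usual crossover of circuit theory. Draw it with simple crossings, which cut each edge into arcs. The arc issuing from an unknown stands for that unknown. Every other arc is a new unknown, and the last arc of the edge replaces the original unknown in the equation. At a crossing, let the incoming arcs $a,b$ lie to the west and north, and their continuations $a',b'$ to the east and south. Put a new unknown $c$ at the centre, and put the equations
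$$a+b+c=0,\qquad b+c+a'=0,\qquad a+c+b'=0$$
to the north-west, north-east and south-west. They are equivalent to $c=-a-b$, $a'=a$, $b'=b$, and the new graph is planar.

Write the final system as $w\tau=0$, where $w$ is a nonnegative $m\times n$ matrix. Then $\tau\mapsto(\xi,w\tau)$ is an isomorphism of $\R^n$ onto $\R^{d'}\times\R^m$. Moreover, there are $a_i\in\R$ such that $\sum_ia_i|\tau_i|^q=G(\xi)$ whenever $w\tau=0$.

\textit{Step 4: the network.} For $t\in\R^n$, set $\tau_i:=|t_i|^{p-2}t_i$ and $v:=w\tau$. Given $T>0$, consider
$$F_0(t,\sigma):=\sum_ia_i|t_i|^p-pT\,\sigma\cdot v+|\sigma|_p^p,\qquad\sigma\in\R^m .$$
Its minimum in $\sigma$ is $\sum_ia_i|\tau_i|^q-(p-1)T^q|v|_q^q$, attained at $\sigma_h=|Tv_h|^{q-2}Tv_h$. If $F_0(t,\sigma)\le0$ and $(t,\sigma)\ne0$, then $v\ne0$ or $\xi\in U$. On the open cone defined by this alternative, let $\tilde\beta(t,\sigma)\in X*S^{m-1}$ be the normalization of
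$$\big(\operatorname{dist}(\xi,\R^{d'}\setminus U)\,\beta(\xi),\ v\big),$$
the first entry being zero if $\xi\notin U$.

Conversely, take $(rx,v)\in X*S^{m-1}$, with $x\in X$ and $r\ge0$. Let $\tilde\alpha(rx,v):=(t,\sigma)$, where $t$ corresponds to $(\xi,w\tau)=(r\alpha(x),v)$ and $\sigma$ is the minimizer above. At points with $v=0$ we have $F_0\circ\tilde\alpha=G(\alpha(x))<0$. By compactness, $F_0\circ\tilde\alpha<0$ everywhere if $T$ is large. The map $\tilde\beta\circ\tilde\alpha$ multiplies the first entry by a positive continuous factor and normalizes, so it is homotopic to the identity. Thus $F_0$ represents $X*S^{m-1}$.

Finally, for $\eta>0$ consider the planar network form
$$F_\eta(t,s):=T\sum_{i,h}w_{hi}\big(|t_i-s_h|^p-|t_i|^p\big)+\eta\sum_ia_i|t_i|^p+\eta^{1-p}|s|_p^p .$$
Since $|\cdot|^p$ is of class $C^1$, we have $\eta^{-1}F_\eta(t,\eta\sigma)\to F_0(t,\sigma)$ uniformly on the unit sphere as $\eta\to0$. Hence $F_\eta$ represents $X*S^{m-1}$ for small $\eta$.

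\smallskip
Part $ii)$ - It suffices to treat $p=1$, because a network form with fixed coefficients depends continuously on $p$. Fix $\delta\in(0,1/2)$ such that the closed $9\delta$-neighbourhood of $X$ lies in $O$. Choose finite symmetric $\delta$-dense sets $\mathcal A\subset X$ and $\Theta\subset S^{d-1}$. For $a\in\mathcal A$, the set $S_a:=\{\theta\in\Theta:\theta\cdot a>\delta\}$ is nonempty. If $|a+b|>4\delta$, a point of $\Theta$ within $\delta$ of $(a+b)/|a+b|$ belongs to $S_a\cap S_b$. Therefore
\begin{equation}\label{disj}
S_a\cap S_b=\emptyset\ \Longrightarrow\ |a+b|\le4\delta .
\end{equation}
For $t\in\R^\Theta$, put $\mu_a(t):=\min_{\theta\in S_a}t_\theta^+$ and $\mu(t):=\sum_a\mu_a(t)$. Define, for $s\in\R^{\mathcal A}$,
$$F(t,s):=\sum_{a\in\mathcal A}\Big[\sum_{\theta\in S_a}\big(|t_\theta-s_a|-|t_\theta|\big)+(\#S_a-1)|s_a|\Big]+\eps|t|_1 .$$
If $s_a\ge0$, then $|t_\theta-s_a|-|t_\theta|=s_a-2\min\{t_\theta^+,s_a\}$. So the bracket is at least $s_a-2\min\{\mu_a(t),s_a\}$, and it equals $-s_a$ when $s_a\le\mu_a(t)$. The case $s_a\le0$ is symmetric. It follows that $\{F\le0\}\setminus\{0\}$ is contained in $U:=\{(t,s):\mu(t)+\mu(-t)>0\}$, and that
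\begin{equation}\label{opt}
F(t,s(t))=-\mu(t)-\mu(-t)+\eps|t|_1\qquad\text{for }s_a(t):=\mu_a(t)-\mu_a(-t).
\end{equation}

When $\mu(t)$ and $\mu(-t)$ are both positive, let
$$x(t):=\frac12\sum_a\Big(\frac{\mu_a(t)}{\mu(t)}-\frac{\mu_a(-t)}{\mu(-t)}\Big)a .$$
By \eqref{disj}, $|x(t)-a|\le8\delta$ whenever $\mu_a(t)>0$. So we can define an odd map $\beta:U\to X*S^0$ by normalizing
$$\big(\min\{\mu(t),\mu(-t)\}\,\rho(x(t)),\ \mu(t)-\mu(-t)\big).$$

For $(rx,v)\in X*S^0$, let $t_\theta:=r\,\theta\cdot x+v$ and $\alpha(rx,v):=(t,s(t))$. Suppose that $v\ge0$, and choose $a\in\mathcal A$ with $|a-x|\le\delta$. Then $\mu_a(t)>0$. By \eqref{opt}, oddness and compactness, $F\circ\alpha<0$ for small $\eps$. Moreover, $|x(t)-x|\le9\delta$ whenever $x(t)$ is defined. Since
$$\mu_{-b}(-t)=\min_{\theta\in S_b}(r\,\theta\cdot x-v)^+\qquad\forall b\in\mathcal A,$$
the number $\mu(t)-\mu(-t)$ has the same sign as $v$, and vanishes with it. We can therefore deform $\beta\circ\alpha$ into the identity. First move $x(t)$ to $x$ along a segment, and then interpolate linearly the two scalar coordinates, normalizing at each time.
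\end{proof}

\subsection{From networks to potentials}
From now on $t\in\R^M$ denotes all the variables of a network form.

\begin{proposition}\label{potential}
Let $D\subset\R^N$, $N\ge2$, be a smooth bounded domain and $\eps>0$. Let $F$ be a network form with integer weights, planar if $N=2$. Then there exist $V\in L^\infty(D)$, numbers $\kappa,c>0$, a bounded linear map $P:L^p(D)\to\R^M$, and an odd map $J$ from $\R^M$ into the Lipschitz functions with compact support in $D$, such that $P\circ J$ is the identity and
\begin{itemize}
\item[$i)$] $Q_V(u)\ge\kappa\big(F(Pu)-\eps|Pu|_p^p\big)+c\|u\|_p^p$ for all $u\in W_0^{1,p}(D)$;
\item[$ii)$] $Q_V(Jt)\le\kappa\big(F(t)+\eps|t|_p^p\big)$ for all $t\in\R^M$.
\end{itemize}
If two forms have the same weights and ordered diagonal coefficients, their potentials can be chosen ordered in the same way.
\end{proposition}

\begin{proof}
\textit{Step 1: rooms.} A \textit{room} is a finite union of unit cubes of the lattice $\Z^N$ that is connected through $(N-1)$-dimensional faces. There are rooms $U_1,\dots,U_M$ with disjoint interiors such that the number of faces common to two rooms is the weight coupling their variables.

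Indeed, let $N\ge3$ and $L>\max w_{hi}$. Label cubes by their lowest corner, and set all coordinates after the third equal to zero. For the $i$-th variable of the first group, take the cubes $(a,2i,0)$ with $0\le a\le2L(m+1)$, and the cubes $(2Lh+a,2i,1)$ with $1\le h\le m$, $0\le a<w_{hi}$. For the $h$-th variable of the second group, take the cubes $(2Lh+a,b,2)$ with $0\le a<L$, $0\le b\le2n$. If $N=2$, draw the graph on a fine grid and thicken each vertex, together with its half-edges, into a room. Let the two halves of an edge end in adjacent parallel rows that overlap in $w_{hi}$ squares.

Let $U_0$ be the union of the remaining cubes, and put $t_0:=0$. Let $\mathcal E$ be the finite set of faces $e$ separating two different sets $U_{e^-}$ and $U_{e^+}$. With suitable $a_i'\in\R$,
$$F(t)=\sum_{e\in\mathcal E}|t_{e^+}-t_{e^-}|^p+\sum_{i=1}^Ma_i'|t_i|^p .$$
The statement is invariant under dilations and translations of $D$. So we may assume that $D$ contains every lattice cube meeting $U_1\cup\dots\cup U_M$.

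Let $0<\ell<1/8$ be small. The constants $C$ below do not depend on $\ell$. Denote by $d(x)$ the $\ell^\infty$-distance from $x$ to $\bigcup_{e\in\mathcal E}e$, and set $K:=\{x\in D:d(x)\ge2\ell\}$. For $e\in\mathcal E$, let $e'\subset e$ be the concentric face of side $1-4\ell$. Let $T_e:=e'\times(-2\ell,2\ell)$, with coordinates $(y,r)$ and with $r>0$ in $U_{e^+}$. These boxes have disjoint interiors, they do not meet $K$, and $d=|r|$ in each of them.

For $i\ge1$, let $\omega_i$ be the cube of side $1/2$ concentric with a fixed cube of $U_i$, and let $P_iu$ be the mean of $u$ over $\omega_i$. Put $\omega_0:=K\cap U_0$ and $B(u):=\int_K|\nabla u|^p+\int_{\omega_0}|u|^p$. The set $K$ contains the concentric cubes of side $1-4\ell$ of all lattice cubes in $D$. It also contains the convex hull of two of them if they are adjacent and belong to the same room. Hence, with $t=Pu$, the Poincar\'e and trace inequalities give
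\begin{equation}\label{trace}
\sum_{e,\pm}\|u(\cdot,\pm2\ell)-t_{e^\pm}\|_{L^p(e')}^p+\sum_{i\ge1}\|u-t_i\|_{L^p(\omega_i)}^p\le CB(u).
\end{equation}

\textit{Step 2: walls.} For a bounded vector field $z$, let
$$R(u):=|\nabla u|^p-z\cdot\nabla(|u|^p)+(p-1)|z|^q|u|^p,$$
where the last term is omitted if $p=1$.

\begin{claim}\label{walls}
There are $\kappa\in(0,\sqrt\ell\,]$ and a field $z$ vanishing on $K$, Lipschitz if $p=1$, with the following properties.
\begin{itemize}
\item[$(R_1)$] $R(u)\ge0$, and $\int_DR(u)\ge c_1E(u)$ on $W_0^{1,p}(D)$ for some $c_1=c_1(\ell)>0$.
\item[$(R_2)$] For a.e. $y\in e'$, setting $\varrho(y)^p:=\kappa^{-1}\int_{-2\ell}^{2\ell}R(u)(y,r)\,dr$, one has
$$|u(y,2\ell)-u(y,-2\ell)|\le(1+8\ell)\varrho(y)+2\ell\big(|u(y,2\ell)|+|u(y,-2\ell)|\big).$$
\item[$(R_3)$] There is an odd map $J$ into the Lipschitz functions such that $Jt=t_i$ on $K\cap U_i$ for $0\le i\le M$, and
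$$\int_DR(Jt)\le\kappa\Big(\sum_e|t_{e^+}-t_{e^-}|^p+C\sqrt\ell\,|t|_p^p\Big).$$
\end{itemize}
\end{claim}

To prove the claim, write $\bar t:=\sum_it_i\mathbf 1_{U_i}$, and suppose first that $p>1$. Let $\kappa:=\ell^p(2\ell)^{1-p}$ and $\delta\in(0,\ell)$. Define $\phi:=\ell$ where $d\le\ell$ and $\phi:=1$ where $d\ge\ell+\delta$, with $\log\phi$ an affine function of $d$ in between. Take $z:=|\nabla\log\phi|^{p-2}\nabla\log\phi$. Writing $u=\phi f$, $a:=f\nabla\phi$ and $b:=\phi\nabla f$, we obtain Picone's identity
$$R(u)=|a+b|^p-|a|^p-p|a|^{p-2}a\cdot b\ge0 .$$
By strict convexity and homogeneity, for every $\theta>0$ there is $C_\theta$, depending only on $\theta,p,N$, such that $|b|\le\theta|a|+C_\theta R(u)^{1/p}$. That is,
\begin{equation}\label{gradf}
|\nabla f|\le\theta|\nabla\log\phi|\,|f|+C_\theta\,\phi^{-1}R(u)^{1/p}.
\end{equation}
Taking $\theta$ small and using the Poincar\'e inequality for $f$, we get $(R_1)$.

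Next we estimate $f(y,\cdot)$ by H\"older's inequality. For $|r|<\ell$ we have $R(u)=\ell^p|\nabla f|^p$, so $|f(y,\ell)-f(y,-\ell)|\le\varrho$. On $[\ell+\delta,2\ell]$ we have $R(u)=|\nabla f|^p$, so the variation of $f$ there is at most $\ell\varrho$. On $[\ell,\ell+\delta]$, by \eqref{gradf}, the variation is at most
$$\theta\log(1/\ell)\sup_{[\ell,2\ell]}|f|+C_\theta(\delta/2\ell)^{1/q}\varrho .$$
Choose $\theta:=\ell/\log(1/\ell)$, and then $\delta$ with $C_\theta(\delta/2\ell)^{1/q}\le\ell$. The variation $v$ of $f$ on $[\ell,2\ell]$ then satisfies $v\le\ell(|u(y,2\ell)|+v)+2\ell\varrho$. Hence $v\le2\ell|u(y,2\ell)|+4\ell\varrho$. The same holds on $[-2\ell,-\ell]$, and $(R_2)$ follows.

For $(R_3)$, let $f_t(x)$ be the mean of $\bar t$ over $x+[-\ell,\ell]^N$, and set $Jt:=\phi f_t$. Then $R(Jt)=0$ where $d>\ell$, while $R(Jt)=\ell^p|\nabla f_t|^p$ where $d<\ell$. In $e'\times(-\ell,\ell)$ one has $|\nabla f_t|=|t_{e^+}-t_{e^-}|/2\ell$. The rest of $\{d<\ell\}$ has measure at most $C\ell^2$, and there $|\nabla f_t|\le C|t|_p/\ell$. This gives $(R_3)$.

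Suppose now that $p=1$, and let $\kappa:=\sqrt\ell$. Choose $\chi:e'\to[0,1]$ with Lipschitz constant $C/\ell$, vanishing on $\partial e'$ and equal to $1$ outside a set of measure $C\ell$. Choose an odd Lipschitz function $g$ with $|g|\le1$, $g=1$ on $[\ell/2,\ell]$ and $g(2\ell)=0$. Put $z:=(1-\kappa)\chi(y)g(r)\nabla r$ in each $T_e$, and $z:=0$ elsewhere. Then $R(u)\ge\kappa|\nabla u|$, which gives $(R_1)$ and $(R_2)$.

Let $h=0$ on $[0,\ell/2]$ and $h=1$ on $[\ell,\infty)$, with $h$ affine in between. Let $m_e$ be the point of the segment from $t_{e^-}$ to $t_{e^+}$ that is closest to zero. Define
$$Jt:=h(d)\,\bar t+\sum_em_e\,\chi(y)\big(1-h(|r|)\big)\mathbf 1_{T_e}.$$
In the part of $T_e$ where $\chi=1$ we have $|Jt|=|m_e|+h(|r|)|t_{e^\pm}-m_e|$ for $\pm r>0$. Thus $R(Jt)=\kappa|\nabla Jt|$ there, and its integral in $r$ is $\kappa|t_{e^+}-t_{e^-}|$. Elsewhere $R(Jt)\le C|t|_1/\ell$, and $R(Jt)$ vanishes outside a set of measure $C\ell^2$. This completes the proof of the claim.

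\textit{Step 3: conclusion.} Consider
$$Q(u):=\int_DR(u)+\int_{\omega_0}|u|^p+2^N\kappa\sum_{i\ge1}a_i'\int_{\omega_i}|u|^p .$$
By $(R_3)$, $P\circ J$ is the identity and $Q(Jt)\le\kappa(F(t)+C\sqrt\ell\,|t|_p^p)$.

For the lower bound, let $t=Pu$ and $\varrho_e^p:=\kappa^{-1}\int_{T_e}R(u)$. From $(R_2)$ and \eqref{trace},
$$(1-4\ell)^{(N-1)/p}|t_{e^+}-t_{e^-}|\le(1+8\ell)\varrho_e+C\ell|t|_p+CB(u)^{1/p}.$$
Fix $\tau\in(0,1)$. For small $\ell$ we deduce that $|t_{e^+}-t_{e^-}|^p\le(1+\tau)\varrho_e^p+\tau|t|_p^p+C_\tau B(u)$. Multiplying by $(1-\tau)/(1+\tau)$, we get
$$|t_{e^+}-t_{e^-}|^p\le(1-\tau)\varrho_e^p+C\tau|t|_p^p+C_\tau B(u).$$
By \eqref{trace}, we also have $\big||t_i|^p-2^N\int_{\omega_i}|u|^p\big|\le\tau|t|_p^p+C_\tau B(u)$. Summing,
$$\kappa F(t)\le(1-\tau)\sum_e\int_{T_e}R(u)+2^N\kappa\sum_{i\ge1}a_i'\int_{\omega_i}|u|^p+C\tau\kappa|t|_p^p+C_\tau\kappa B(u).$$
Take $\ell$ so small that $C_\tau\kappa\le1-\tau$. Since $R(u)=|\nabla u|^p$ on $K$, property $(R_1)$ yields
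$$Q(u)\ge\kappa\big(F(t)-C\tau|t|_p^p\big)+\tau c_1E(u).$$
We now fix $\tau$, and then $\ell$, so that $C\tau$ and $C\sqrt\ell$ are smaller than $\eps/2$.

If $p>1$, replace $z$ by smooth uniformly bounded fields converging to it almost everywhere. By the H\"older and Sobolev inequalities, this changes $Q(u)$ by $o(1)E(u)$, uniformly in $u$. So we may assume in all cases that $z$ is Lipschitz. An integration by parts then gives $Q=Q_V$ with $V\in L^\infty(D)$, and $i)$ and $ii)$ follow. Finally, the same $\ell$ and $z$ serve for two forms with equal weights, and $V$ is then nondecreasing in the diagonal coefficients.
\end{proof}

\subsection{From potentials to domains}

\begin{lemma}\label{holes}
Let $N\ge2$, $1\le p\le N$, let $D$ be a smooth bounded domain, and let $W\in L^\infty(D)$ with $W\ge1$. There are perforations $\Omega_\eta$ of $D$, with $|D\setminus\Omega_\eta|\to0$ as $\eta\to0$, such that for given $\delta,L>0$ and all small $\eta$:
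\begin{itemize}
\item[$i)$] for each $u\in W_0^{1,p}(\Omega_\eta)$ there is $\tilde u\in W_0^{1,p}(D)$ with $\|\tilde u-u\|_p\le\delta E(u)^{1/p}$ and $Q_W(\tilde u)\le(1+\delta)E(u)$;
\item[$ii)$] there is a Lipschitz function $\chi$ such that, if $v$ has compact support in $D$ and $\|v\|_\infty+\|\nabla v\|_\infty\le L$, then $\chi v\in W_0^{1,p}(\Omega_\eta)$, $\|\chi v-v\|_p\le\delta$ and $E(\chi v)\le Q_W(v)+\delta$.
\end{itemize}
Moreover, $\lambda_k^*(\Omega_\eta)\to\lambda_k^*(D,W)$ for every $k$ and each of the three indices.
\end{lemma}

\begin{proof}
Let $\operatorname{cap}(r,r')$ be the infimum of $\int_{B_{r'}\setminus B_r}|\nabla v|^p$ over the radial Lipschitz functions with $v(r)=0$ and $v(r')=1$. It equals $|S^{N-1}|r^{N-1}$ if $p=1$, and
$$|S^{N-1}|\Big(\int_r^{r'}s^{-\frac{N-1}{p-1}}ds\Big)^{1-p}\qquad\text{if }p>1 .$$
Let $K_j$ be the closed cubes of the grid $\eta\Z^N$ contained in $D$. Let $x_j$ be their centres and $W_j$ the mean of $W$ over $K_j$. Since $p\le N$, for small $\eta$ we can define $r_j$ by $\operatorname{cap}(r_j,\eta/2)=W_j\eta^N$. The formulas above show that, uniformly in $j$,
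\begin{equation}\label{cap}
r_j=o(\eta),\qquad\operatorname{cap}(r_j,\theta\eta)=(1+o(1))W_j\eta^N\quad\text{for each fixed }\theta\in(0,1/2).
\end{equation}
We set $\Omega_\eta:=D\setminus\bigcup_j\overline B_{r_j}(x_j)$.

Part $i)$ - Fix $n\in\N$. In each $K_j$ consider the annuli $\{2^{-k-1}\eta<|x-x_j|<2^{-k}\eta\}$, $1\le k\le n$. One of them, $A_j$, satisfies $\int_{A_j}|\nabla u|^p\le\frac1n\int_{K_j}|\nabla u|^p$. Let $B_j$ be the ball enclosed by $A_j$, and let $m_j$ be the mean of $u$ on $\partial B_j$. Define $\tilde u:=m_j+\psi_j(u-m_j)$ in $K_j$, where $\psi_j$ is a radial function that increases linearly from $0$ to $1$ across $A_j$. Put $\tilde u:=u$ outside the cubes. The Poincar\'e inequality in $A_j$ gives
$$\int_{K_j}|\nabla\tilde u|^p\le\int_{K_j\setminus B_j}|\nabla u|^p+\frac Cn\int_{K_j}|\nabla u|^p .$$
Passing to spherical means and using Jensen's inequality, we obtain
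$$\int_{B_j}|\nabla u|^p\ge\operatorname{cap}(r_j,\eta/2)|m_j|^p=\int_{K_j}W|m_j|^p .$$
Furthermore,
$$\|\tilde u-m_j\|_{L^p(K_j)}\le\|u-m_j\|_{L^p(K_j)}\le C_n\eta\|\nabla u\|_{L^p(K_j)}.$$
By the Sobolev inequality, the integral of $|u|^p$ outside the cubes is $o(1)E(u)$. Summing over $j$, we find $Q_W(\tilde u)\le(1+C/n+o(1))E(u)$ and $\|\tilde u-u\|_p=o(1)E(u)^{1/p}$. It remains to choose $n$ large.

Part $ii)$ - Let $\chi=1$ outside $Z:=\bigcup_jB_{\theta\eta}(x_j)$ and $\chi=0$ in the holes. In each $B_{\theta\eta}(x_j)$, let $\chi$ be radial, with values in $[0,1]$, and almost optimal for $\operatorname{cap}(r_j,\theta\eta)$. By \eqref{cap}, $\|v\nabla\chi\|_p^p\le\int W|v|^p+o(1)$, uniformly in $v$. Since $|Z|\le C\theta^N$ and
$$E(\chi v)\le E(v)+\big(\|v\nabla\chi\|_p+L|Z|^{1/p}\big)^p,$$
it is enough to take $\theta$ small.

We turn to the minimax values. Let $A\subset\M(D)$ be compact and symmetric. Apply the operator $T_{\delta'}$ of Lemma \ref{smooth}, multiply by $\chi$ and normalize. This is an odd map into $\M(\Omega_\eta)$. Letting $\eta\to0$, $\delta\to0$ and $\delta'\to0$ in this order, we obtain $\limsup\lambda_k^*(\Omega_\eta)\le\lambda_k^*(D,W)$.

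Conversely, let $A\subset\M^\lambda(\Omega_\eta)$ be compact and symmetric. For $u\in A$ we have $\|T_{\delta'}u-T_{\delta'}\tilde u\|_{C^1}\le C(\delta',\lambda)\delta$. So, if $\delta$ is small in terms of $\delta'$ and $\lambda$, Part $i)$ gives
$$Q_W(T_{\delta'}u)\le\lambda+O(\delta'),\qquad\|T_{\delta'}u\|_p=1+O(\delta').$$
The normalization of $T_{\delta'}$ is an odd map of $A$ into $\M(D)$, and the opposite inequality follows.
\end{proof}

We can now prove the main abstract result.

\begin{theorem}\label{universal}
Assume $(H)$. Let $D\subset\R^N$ be a smooth bounded domain and $X$ a $\Z_2$-polyhedron. Then there exist $m\ge1$, a perforation $\Omega$ of $D$, numbers $a<b$ and odd maps
$$Y:=X*S^{m-1}\longrightarrow\M^a(\Omega)\subset\M^b(\Omega)\longrightarrow Y$$
whose composition is homotopic to the identity. In particular, for each of the three indices,
\begin{equation}\label{gap}
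\lambda_k^*(\Omega)\le a\quad\text{if }k\le\gamma_*(Y),\qquad\lambda_k^*(\Omega)\ge b\quad\text{if }k>\gamma_*(Y).
\end{equation}
If $N\ge3$ and $1\le p<p_0(X)$, one can take $m=1$.
\end{theorem}

\begin{proof}
By Proposition \ref{network}, a network form $F$ with integer weights, planar if $N=2$, represents $Y$. Let $U,\alpha,\beta$ be the corresponding data, with $|\alpha|_p=1$. Choose $\eps>0$ such that
$$F\circ\alpha\le-2\eps,\qquad\{t\ne0:F(t)\le\eps|t|_p^p\}\subset U .$$
Take $V,\kappa,c,P,J$ from Proposition \ref{potential}. Set $\Lambda:=1+\|V\|_\infty$ and $W:=V+\Lambda$. Let $\Omega:=\Omega_\eta$ be given by Lemma \ref{holes}, with $\delta$ and then $\eta$ small.

For $v$ in the compact set $J\alpha(Y)$ we have $Q_W(v)\le\Lambda\|v\|_p^p-\kappa\eps$. By Lemma \ref{holes} - Part $ii)$, the normalization of $\chi J\alpha$ is an odd map $Y\to\M^a(\Omega)$ for some $a<\Lambda$.

Now put $b:=\Lambda+c/2$ and let $u\in\M^b(\Omega)$. By Lemma \ref{holes} - Part $i)$,
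$$Q_V(\tilde u)\le c/2+O(\delta),\qquad\|\tilde u\|_p=1+O(\delta),\qquad P\tilde u=Pu+O(\delta).$$
Proposition \ref{potential} - Part $i)$ then gives $\kappa(F(Pu)-\eps|Pu|_p^p)\le-c/2+O(\delta)<0$. Hence $Pu\in U$, and $\beta\circ P$ is an odd map $\M^b(\Omega)\to Y$.

Finally, $P(\chi J\alpha)=\alpha+O(\delta)$, so the segment between these two maps lies in $U$. The composition is therefore homotopic to $\beta\circ\alpha$, and thus to the identity. Property \eqref{gap} follows from Proposition \ref{index} - Part $i)$.
\end{proof}

\begin{remark}\rm
For every $\lambda\in[a,b]$, the homology of $Y$ is a direct summand of that of $\M^\lambda(\Omega)$. Taking for $X$ two disjoint copies of a polyhedron, we see that any finitely generated abelian group occurs as a summand in the homology of such a sublevel set.
\end{remark}

\section{Some applications to minimax eigenvalues}

\subsection{The three sequences are different}
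In this subsection we answer Question 1.

\begin{theorem}\label{main1}
Assume $(H)$. Let $D\subset\R^N$ be a smooth bounded domain and $j\in\N$. Then
\begin{itemize}
\item[$i)$] there are a perforation $\Omega$ of $D$ and $k\in\N$ such that $\lambda_{k+j}^g(\Omega)<\lambda_k^c(\Omega)$;
\item[$ii)$] there are a perforation $\Omega$ of $D$ and $k\in\N$ such that $\lambda_{k+j}^c(\Omega)<\lambda_k^s(\Omega)$.
\end{itemize}
If $N\ge3$ and $p=1$, or $p$ is close enough to $1$ in terms of $j$, one can take $k=4$ in $i)$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{universal} to the polyhedra $X$ and $X'$ of Lemma \ref{examples}. By \eqref{gap}, Part $i)$ holds with $k=m+3$, and Part $ii)$ with $k=m+d-2-j$.
\end{proof}

The next result shows that the sequences differ even as sets of real numbers.

\begin{theorem}\label{main2}
Assume $(H)$, let $D\subset\R^N$ be a smooth bounded domain, and let $(*,\circ)$ be one of the pairs $(g,c)$, $(c,s)$. Then there are a perforation $\Omega$ of $D$ and $k,l\in\N$ such that
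$$\lambda_k^\circ(\Omega)<\lambda_l^*(\Omega)<\lambda_{k+1}^\circ(\Omega).$$
\end{theorem}

\begin{proof}
For a network form $F$ on $\R^M$, let $\mu_k^*(F)$ be the infimum of $\max_AF$ over the compact symmetric sets $A\subset\{|t|_p=1\}$ with $\gamma_*(A)\ge k$. It is $+\infty$ for $k>M$. We call these numbers the levels of $F$, and denote by $n^*(F)$ the number of negative ones. If $F$ represents $Y$, then $n^*(F)=\gamma_*(Y)$ for all three indices. So Lemma \ref{examples} and Proposition \ref{network} provide $F$ with integer weights, planar if $N=2$, such that $n^*(F)>n^\circ(F)$.

Let $F^{(r)}$ be the restriction of $F$ to $\R^r\times\{0\}$, for $0\le r\le M$. After adding to $F$ a small multiple of $|t|_p^p$, we may assume that no level of any $F^{(r)}$ is zero. We have
$$n^*(F^{(r+1)})\le n^*(F^{(r)})+1 .$$
Indeed, let $A$ be a compact symmetric subset of $\{F^{(r+1)}<0\}$. For small $\delta$, the part of $A$ where $|t_{r+1}|\le\delta$ projects into $\{F^{(r)}<0\}$. The part where $|t_{r+1}|\ge\delta$ maps oddly into $S^0$. It remains to use Proposition \ref{index} - Part $ii)$.

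Both counts are nondecreasing in $r$ and start from zero. Hence there is $r$ such that
$$l:=n^*(F^{(r+1)})>n^*(F^{(r)}),\qquad k:=n^\circ(F^{(r+1)})=n^\circ(F^{(r)}).$$
Here $k\ge1$ because $l\ge1$. Define
$$F_0:=F+T\sum_{i>r}|t_i|^p,\qquad F_1:=F+T\sum_{i>r+1}|t_i|^p .$$
For large $T$, the levels of $F_0$ and $F_1$ have the same signs as those of $F^{(r)}$ and $F^{(r+1)}$, respectively. This holds because the points of the unit sphere where $F_0\le1$ or $F_1\le1$ lie within $O(T^{-1/p})$ of the corresponding subspace, and can be projected onto it.

Take $\eps$ smaller than the absolute values of all levels of $F_0$ and $F_1$. Proposition \ref{potential} gives potentials $V_1\le V_0$. Using the maps $J$ and $P$, we see that each minimax value of $Q_{V_i}$ has the sign of the corresponding level of $F_i$. Put $V_\theta:=(1-\theta)V_0+\theta V_1$. By monotonicity,
$$\lambda_k^\circ(D,V_\theta)<0<\lambda_{k+1}^\circ(D,V_\theta)\qquad\forall\theta\in[0,1],$$
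whereas $\lambda_l^*(D,V_0)>0>\lambda_l^*(D,V_1)$. Choose $\theta$ with $\lambda_l^*(D,V_\theta)=0$. The conclusion follows from the last assertion of Lemma \ref{holes}, applied to $W:=V_\theta+1+\|V_\theta\|_\infty$.
\end{proof}

\subsection{The first three eigenvalues}
In this subsection we show that the value $k=4$ in Theorem \ref{main1} is the smallest possible.

\begin{theorem}\label{three}
For every bounded open set $\Omega\subset\R^N$ and every $p\ge1$,
$$\lambda_k^g(\Omega)=\lambda_k^c(\Omega)=\lambda_k^s(\Omega),\qquad k=1,2,3 .$$
\end{theorem}

\begin{proof}
The case $k=1$ is trivial. Let $k\in\{2,3\}$, $\lambda>\lambda_k^g(\Omega)$ and $Q(u):=E(u)-\lambda\|u\|_p^p$. By \eqref{order}, it suffices to construct an odd map $S^{k-1}\to\{Q<0\}$. Consider the open symmetric set
$$\mathcal O:=\{u\in W_0^{1,p}(\Omega):\ Q(u^+)<0,\ Q(u^-)<0\}$$
and the continuous function $G(u):=\max\{-Q(u^+),0\}$. Since $Q(u)=Q(u^+)+Q(u^-)$, we have $G(u)+G(-u)>0$ on $\{Q<0\}$.

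If $\mathcal O$ were empty, $G(u)-G(-u)$ would not vanish on $\{Q<0\}$, and compact symmetric subsets of $\{Q<0\}$ would have genus at most $1$. If no path in $\mathcal O$ joined a point to its antipode, there would be an odd locally constant function $\epsilon:\mathcal O\to\{\pm1\}$. Then
$$u\mapsto\big(G(u)-G(-u),\ \epsilon(u)G(u)G(-u)\big),$$
with second entry zero outside $\mathcal O$, would be an odd map $\{Q<0\}\to\R^2\setminus\{0\}$, and the genus would be at most $2$. Therefore there is an odd map $f:S^{k-2}\to\mathcal O$.

We now contract $f$ in $\{Q<0\}$, through maps that need not be odd. First deform it into $f^+$ along $f^+-sf^-$, $0\le s\le1$. Next fix $v\ge0$ with $Q(v)<0$, and use
$$f_s:=\big((1-s)(f^+)^p+sv^p\big)^{1/p}.$$
H\"older's inequality gives the familiar estimate $Q(f_s)\le(1-s)Q(f^+)+sQ(v)<0$. This homotopy is continuous in $W_0^{1,p}(\Omega)$, because it is linear if $p=1$, while for $p>1$ the norm $|\cdot|_p$ on $\R^2$ is Lipschitz and of class $C^1$ away from the origin. Thus $f$ extends to the upper hemisphere of $S^{k-1}$, and by oddness to the whole sphere.
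\end{proof}

\subsection{A Weyl law for each sequence}
The genus is subadditive and the spherical index is superadditive. We show that either property alone is enough for a Weyl law. The missing inequality is obtained by completing the domain to a cube, an idea used in \cite{LMN,Mazurowski}. Let $n^*(\lambda,\Omega):=\#\{k:\lambda_k^*(\Omega)<\lambda\}$.

\begin{theorem}\label{Weyl}
Let $N\ge1$ and $p\ge1$. There are constants $0<C^s\le C^c\le C^g<\infty$, depending only on $N$ and $p$, such that
$$\lim_{\lambda\to\infty}\lambda^{-N/p}\,n^*(\lambda,\Omega)=C^*|\Omega|$$
for every bounded open set $\Omega\subset\R^N$ with $|\partial\Omega|=0$.
\end{theorem}

\begin{proof}
The number $n^*(\lambda,\Omega)$ is the supremum of the indices of the compact symmetric subsets of $\{u\in W_0^{1,p}(\Omega):E(u)<\lambda\|u\|_p^p\}$.

First let $*\in\{g,c\}$. Let $\nu(\lambda)$ be the analogous supremum in $W^{1,p}((0,1)^N)$. For a cube of side $r$ it becomes $\nu(\lambda r^p)$. We use the following consequence of Proposition \ref{index} - Part $ii)$. If a finite sum of even continuous functions is negative on a compact symmetric set $A$, then $A$ is covered by compact symmetric sets on each of which one summand is negative. So $\gamma_*(A)$ is at most the sum of their indices.

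Subdividing the unit cube, we obtain $\nu(l^p\lambda)\le l^N\nu(\lambda)$ for every $l\in\N$. By the Poincar\'e inequality, $\nu(\lambda)\le1$ for small $\lambda$, because the mean value is then a nonvanishing odd map. As $\nu$ is nondecreasing, $\lambda^{-N/p}\nu(\lambda)$ converges to its infimum $C^*<\infty$. Covering $\overline\Omega$ by the cubes of a fine grid gives
$$\limsup_{\lambda\to\infty}\lambda^{-N/p}n^*(\lambda,\Omega)\le C^*|\Omega| .$$

For the reverse inequality, subdivide a cube $K\supset\overline\Omega$ into closed cubes of side $r$. Let $\Omega'$ be the union of those contained in $\Omega$. Choose Lipschitz functions $\chi_1,\chi_2\ge0$ with $\chi_1^p+\chi_2^p=1$, such that $\chi_1$ has compact support in $\Omega$ and $\chi_2=0$ on $\Omega'$. Given $\eps>0$, there is $C$ such that
$$E(\chi_1u)+E(\chi_2u)\le(1+\eps)E(u)+C\|u\|_p^p\qquad\forall u\in W^{1,p}(K).$$
Put $\lambda':=(1+\eps)\lambda+C$, and split the integrals of $\chi_2u$ over the cubes not contained in $\Omega$. We find
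$$\nu(\lambda|K|^{p/N})\le n^*(\lambda',\Omega)+r^{-N}(|K|-|\Omega'|)\,\nu(\lambda'r^p).$$
Divide by $\lambda^{N/p}$, and let $\lambda\to\infty$, $\eps\to0$ and $r\to0$ in this order. This gives $\liminf\lambda^{-N/p}n^*(\lambda,\Omega)\ge C^*|\Omega|$.

Now let $*=s$. If $\Omega_1,\dots,\Omega_l$ are disjoint open subsets of $\Omega$, then
$$n^s(\lambda,\Omega)\ge\sum_in^s(\lambda,\Omega_i),$$
as one sees by adding the homogeneous extensions of odd maps of spheres. Hence, for the unit cube, $\lambda^{-N/p}n^s(\lambda,(0,1)^N)$ converges to its supremum $C^s$. This number is positive, and $C^s\le C^c\le C^g$ by \eqref{order}. Packing cubes into $\Omega$ gives $\liminf\lambda^{-N/p}n^s(\lambda,\Omega)\ge C^s|\Omega|$. Packing into $K$ the set $\Omega$ together with cubes contained in $K\setminus\overline\Omega$ gives
$$C^s|K|\ge\limsup_{\lambda\to\infty}\lambda^{-N/p}n^s(\lambda,\Omega)+C^s(|K|-|\Omega|).$$
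This completes the proof.
\end{proof}

\end{document}
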